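\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\newtheorem{corointro}[theointro]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\newtheorem*{remintro}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
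\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\tr}{tr}

\title{Periods and $\cL$-invariants of the quotients of Drinfeld's symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact quotient of the Drinfeld symmetric space of dimension $d$ over a finite extension $K$ of $\Q_p$. The de Rham cohomology of $X$ has two gradings, one coming from the Hodge filtration and one from Frobenius. We compute the matrix which compares them. Each entry is the cup product with an explicit cocycle made of $p$-adic Aomoto polylogarithms, and this determines the filtered $(\varphi,N)$-module of $X$. The entries next to the diagonal only involve logarithms of cross-ratios. From them we deduce the equality of the cohomological and analytic $\cL$-invariants of $X$, conjectured by Besser and de Shalit. The proof is local and applies to every $K$, every $d$ and every torsion-free cocompact lattice.
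\end{abstract}

\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Q_p$, with valuation $v$ and residue field $\mathbb F_q$, and let $V$ be a $K$-vector space of dimension $d+1\ge 2$. We view the elements of $V$ as linear forms on $\PP^d$. Drinfeld's symmetric space $\HH$ is the open part of $\PP^d$ where no nonzero element of $V$ vanishes. If $\Gamma$ is a discrete, cocompact and torsion-free subgroup of $G=\mathrm{PGL}(V)$, then $X=\Gamma\backslash\HH$ is a smooth projective variety with semistable reduction \cite{Mus}. Our purpose is to recover the $p$-adic Hodge theory of $X$ from the action of $\Gamma$ on $\HH$.

For curves this is the comparison between the $\cL$-invariant of Fontaine and Mazur and those which Teitelbaum \cite{Tei} and Coleman defined by $p$-adic integration. It was established in \cite{IS2,CI}. Besser and de Shalit \cite{BdS} introduced both kinds of invariants in any dimension, with finite polynomial cohomology \cite{Bes} in place of Coleman integration, and conjectured that they agree. For $d\ge2$ these invariants describe only a part of the Hodge filtration. The remaining parameters are known as higher $\cL$-invariants.

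We need some notation to state the results. The covering $\HH\to X$ defines a decreasing filtration $F_\Gamma^\bullet$ on $D=H^d_\dR(X)$, with graded pieces
\[D_s:=\gr_\Gamma^{d-s}D=H^{d-s}(\Gamma,H^s_\dR(\HH)),\qquad 0\le s\le d.\]
Fix a branch $\log$ of the logarithm. Then $D$ carries a $K$-linear Frobenius $\Phi$ and a monodromy operator $N$, and the filtration has two splittings
\[h_s:D_s\xrightarrow{\sim}\Fil^sD\cap F_\Gamma^{d-s}D,\qquad f_s:D_s\xrightarrow{\sim}D^{\Phi=q^s}.\]
The \emph{periods} $\eta_{s,j}:D_s\to D_j$ and the maps $\nu_s:D_s\to D_{s-1}$ are defined by
\[h_s=\sum_{j\le s}f_j\,\eta_{s,j},\qquad Nf_s=f_{s-1}\nu_s .\]
On primitive cohomology the maps $\nu_s$, $1\le s\le d$, are bijective \cite{SS,dS,Ito}. The cohomological $\cL$-invariant is the endomorphism $\cL^{\rm coh}_s=\nu_s^{-1}\eta_{s,s-1}$ of the primitive part of $D_s$.

On the analytic side, let $\Omega^s_{\log}$ be the space of bounded logarithmic $s$-forms on $\HH$. The primitives of these forms make up an extension of $G$-modules
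\[0\to H^{s-1}_\dR(\HH)\to\cE_s\to\Omega^s_{\log}\to0,\]
in which $\log u_1\cup\dots\cup\log u_s$ is a primitive of $\dlog u_1\wedge\dots\wedge\dlog u_s$ (see Definition \ref{defprim}). Let $\lambda^{\log}_s:D_s\to D_{s-1}$ be its connecting homomorphism. Replacing $\log$ by $v$ gives a map $\lambda^v_s$, which plays the role of Schneider's integral. The analytic $\cL$-invariant is $\cL_s^{\rm an}=(\lambda_s^v)^{-1}\lambda_s^{\log}$, again on the primitive part.

\begin{theointro}\label{theoA}
For $1\le s\le d$ we have $\eta_{s,s-1}=(-1)^d\lambda_s^{\log}$ and $\nu_s=(-1)^d\lambda_s^v$. In particular
\[\cL_s^{\rm coh}=\cL_s^{\rm an}.\]
\end{theointro}

\begin{remintro}\leavevmode
\begin{itemize}
\item We do not use the construction of the integration theory given in \cite{BdS}. We formulate the conjecture through the formal properties of cup products of logarithms, extended by continuity. These are listed in Definition \ref{defprim}. We show that they define $\cE_s$ up to isomorphism, and the theorem holds for any theory which has them. The signs are normalised here independently of \cite{BdS}, so that the Kummer extension of $a\in K^*$ has $\cL$-invariant $\log(a)/v(a)$.
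\item The closest earlier results for $d\ge 2$ are global. Gehrmann \cite{Ge1}, using work of Ding \cite{Ding}, and then Gehrmann and Rosso \cite{GR} identified automorphic $\cL$-invariants with Fontaine--Mazur invariants for certain automorphic representations of definite unitary groups. See \cite{Ge2} for the relation with the invertible functions on $\HH$, and \cite{Wu} for the relation of the cohomological invariants with those of Greenberg and Benois. We use no Hecke operator and no $p$-adic family, and $\Gamma$ need not be a congruence group.
\item A combinatorial formula for $\nu_s$ is due to de Shalit \cite{dS}, building on \cite{AdS}. The new assertion is the one about $\eta_{s,s-1}$.
\end{itemize}
\end{remintro}

Theorem \ref{theoA} is the first case of a formula for all the periods. Fix a finite extension $L/K$ of degree greater than $(d+1)^2$. A tuple $\sigma=(z_0,\dots,z_i)$ of points of $\PP^d(L)$ is \emph{generic} if $\det(l_a(z_{b_c}))_{a,c}\neq0$ whenever $l_1,\dots,l_m\in V$ are linearly independent and $b_1,\dots,b_m$ are distinct indices. Invariant cochains on generic tuples compute the cohomology of $\Gamma$.

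Let $\Z^\sigma$ be the free group on the vertices of $\sigma$ and let $\partial$ be the derivation of $\bigwedge\Z^\sigma$ which sends each vertex to $1$. Put $Q_j(\sigma)=\partial\bigwedge^{j+1}\Z^\sigma$. Then $\theta_j(z_0,\dots,z_j)=\partial(z_0\wedge\dots\wedge z_j)$ is a $j$-cocycle with coefficients in $Q_j$, and the cup product with $\theta_j$ is bijective on cohomology (Lemma \ref{lemtheta}).

To a matrix $g$ of size $k+1$ over $L$ whose minors are all nonzero corresponds a pair of simplices in $\PP^k$. Its $p$-adic period $A_k(g)\in L$ is the $p$-adic Aomoto polylogarithm (see \ref{ssecaomoto}). One has $A_0=1$ and $A_1(g)=\log(g_{00}g_{11}/g_{01}g_{10})$. For sets of indices $I,J$ of the same size, we write $g/g_{IJ}$ for the Schur complement of the submatrix $g_{IJ}$, and $\Sigma I$ for the sum of the elements of $I$.

Finally, let $M_s\subset H^s_\dR(\HH)$ be the closed $\Z_p$-span of the classes
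\[[l_0,\dots,l_s]=\dlog(l_1/l_0)\wedge\dots\wedge\dlog(l_s/l_0),\qquad l_a\in V\setminus\{0\}.\]
It is known that $D_s=H^{d-s}(\Gamma,M_s)\otimes K$.

\begin{theointro}\label{theoB}
Let $0\le j\le s\le d$ and $k=s-j$. For every generic $\sigma=(z_0,\dots,z_s)$ there is a unique bounded continuous linear map $\Theta_{s,j}(\sigma):M_s\to Q_j(\sigma)\otimes M_j\otimes L$ such that, for linearly independent $l_0,\dots,l_s$ and $g=(l_a(z_b))_{a,b}$,
\begin{equation}\label{eqTheta}
\Theta_{s,j}(\sigma)[l_0,\dots,l_s]=(-1)^{jk}\sum_{|I|=|J|=j}(-1)^{\Sigma I+\Sigma J}A_k(g/g_{IJ})\;\bigwedge_{b\in J}z_b\otimes\bigwedge_{a\in I}\dlog l_a .
\end{equation}
The cochain $\Theta_{s,j}$ is a bounded $G$-invariant $s$-cocycle, and for all $c\in D_s$ we have the equality of cohomology classes
\[\eta_{s,j}(c)\cup\theta_j=c\cup\Theta_{s,j}.\]
\end{theointro}

It is part of the statement that the right-hand side of \eqref{eqTheta} is a combination of the classes $[l_{a_0},\dots,l_{a_j}]$. The two theorems determine the filtered $(\varphi,N)$-module of $X$, and therefore the Galois representation $H^d(X_{\bar K},\Q_p)$. The extreme case $s=d$, $j=0$ has the same shape as Teitelbaum's formula.

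\begin{corointro}\label{coroC}
Let $\omega$ be a holomorphic $d$-form on $X$ and let $\mu\in M_d^\Gamma\otimes K$ be the class of its pullback to $\HH$, seen as a measure on tuples of hyperplanes. The projection of $\omega$ to $D^{\Phi=1}=H^d(\Gamma,K)$ is the class of the cocycle
\[(z_0,\dots,z_d)\longmapsto\int A_d\big((l_a(z_b))_{a,b}\big)\,d\mu(l_0,\dots,l_d),\]
where the integrand is $0$ on linearly dependent tuples.
\end{corointro}

\begin{remintro}
A $p$-adic dilogarithm already appears in Schraen's study \cite{Schr} of the de Rham complex of $\HH$ for $\mathrm{GL}_3(\Q_p)$. Qian \cite{Qian} extended that study to $\mathrm{GL}_n(K)$ and proposed a candidate for the Hyodo--Kato splitting in terms of locally analytic representations. Theorem \ref{theoB} computes the Frobenius splitting itself on the cohomology of each quotient. We do not compare the two descriptions, and we only treat constant coefficients.
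\end{remintro}

Let us explain the proof. The \'etale cohomology of $\HH$ is topologically generated by products of Kummer classes of invertible functions. We restrict these classes to the linear spaces spanned by generic tuples. A Lefschetz theorem shows that such a section, taken relative to its faces, has cohomology in a single degree, as in Beilinson's basic lemma \cite{Bei}. The sections therefore behave like the cells of a $G$-equivariant decomposition of $\HH$. The cohomology of a cell is topologically generated by that of pairs of simplices, whose periods are computed by residues. To pass to the limit, we observe that the periods are given by fixed finite linear combinations of elements of the Galois group, so that they are automatically continuous.

\subsection*{Conventions}

We fix a uniformiser $\varpi$ of $K$, with $v(\varpi)=1$, and a lattice $V^\circ\subset V$. We write $C$ for the completion of $\bar K$, $\cG=\Gal(\bar K/L)$, and $\chi$ for the cyclotomic character. The branch of the logarithm satisfies $\log(K^*)\subset K$. For a $\Z_p$-module $M$, the products $M\otimes K$ and $M\otimes L$ are taken over $\Z_p$.

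For an analytic space or a variety $Y$ over $K$ or $L$, we put $\RG(Y)=\mathrm R\!\varprojlim_n\RG(Y_{C,\text{\'et}},\Z/p^n)$ and write $H^a(Y)$ for its cohomology. We represent these objects by complexes which are functorial in $Y$ and for the Galois action, for instance by Godement resolutions. Analytic spaces are Berkovich spaces, except in the proof of Proposition \ref{propdR}. Passing to adic spaces does not change these groups \cite[8.3.5]{Hub}. The Kummer class of an invertible function $u$ is $\kappa(u)\in H^1(Y)(1)$.

We fix a generator $\varepsilon$ of $\Z_p(1)$ and put $t=\log[\varepsilon]$. For $a\in\bar K^*$, let $a^\flat$ be a compatible system of $p$-power roots of $a$. We embed $B_\st$ in $B_\dR$ by $\log[a^\flat]\mapsto\log([a^\flat]/a)+\log a$, and we take $N\log[a^\flat]=-v(a)$.

\section{Drinfeld's symmetric space}

\subsection{Summary of the known results}

Let $\cH=(V\setminus\{0\})/K^*$ be the profinite set of rational hyperplanes. For a function $f$ on $\cH^{s+1}$, consider the conditions
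\begin{itemize}
\item[(R1)] $\sum_a(-1)^af(l_0,\dots,\widehat{l_a},\dots,l_{s+1})=0$ for all $l_0,\dots,l_{s+1}$;
\item[(R2)] $f(l_0,\dots,l_s)=0$ if $l_0,\dots,l_s$ are linearly dependent.
\end{itemize}
They imply that $f$ is alternating. Let $\Sp_s$ be the group of locally constant functions $\cH^{s+1}\to\Z$ which satisfy them. It is a generalised Steinberg representation of $G$. Let $M_s=\Hom(\Sp_s,\Z_p)$, with its profinite topology, and let $[l_0,\dots,l_s]\in M_s$ be the evaluation at $(l_0,\dots,l_s)$. Point 2 below shows that this agrees with the notation of the introduction.

\begin{theo}\label{theoknown}\leavevmode
\begin{enumerate}
\item {\rm\cite[\S\S3--4]{SS}} Let $\cF_s^r$ be the profinite set of flags $0\ne V_1\subsetneq\dots\subsetneq V_r\subset V$ with $\dim V_r\le s$; for $r=0$ it is a point. The complex of locally constant functions $\cF_s^\bullet\to\Z$ has cohomology only in degree $s$, where it is isomorphic to $\Sp_s$. The group $\Sp_s$ is free, and zero for $s>d$. The group $\Sp_s/p^n$ consists of all locally constant functions $\cH^{s+1}\to\Z/p^n$ satisfying {\rm(R1)} and {\rm(R2)}.
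\item {\rm\cite{SS,IS1}} There is a $G$-equivariant isomorphism $\Hom(\Sp_s,K)\cong H^s_\dR(\HH)$ which sends $[l_0,\dots,l_s]$ to $\dlog(l_1/l_0)\wedge\dots\wedge\dlog(l_s/l_0)$. It identifies $M_s\otimes K$ with $\Omega^s_{\log}$ and induces isomorphisms $H^r(\Gamma,M_s)\otimes K\cong H^r(\Gamma,H^s_\dR(\HH))$. The spectral sequence $H^r(\Gamma,H^s_\dR(\HH))\Rightarrow H^{r+s}_\dR(X)$ degenerates.
\item {\rm\cite[Theorem 1.1]{CDN}} The \'etale regulator $M_s\to H^s(\HH)(s)$, which sends $[l_0,\dots,l_s]$ to $\kappa(l_1/l_0)\cup\dots\cup\kappa(l_s/l_0)$, is an isomorphism of $G\times\Gal(\bar K/K)$-modules. Here the Galois action on $M_s$ is trivial.
\end{enumerate}
\end{theo}

We give $H^s_\dR(\HH)$ the topology of pointwise convergence, for which it is a product of copies of $K$. By point 1 the symbols span a dense submodule of $M_s$, and $M_s$ has the following \emph{universal property}. A continuous map from $\cH^{s+1}$ to a product of copies of $\Q_p$ which satisfies (R1) and (R2) extends uniquely to a continuous linear map on $M_s$. Indeed each coordinate is bounded, and after rescaling it can be reduced modulo $p^n$.

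\begin{lem}\label{lemauto}
Let $G_0=\mathrm{GL}(V^\circ)$. Every $\Z_p[G_0]$-linear map from $M_s$ to $M_s$ or to $H^s_\dR(\HH)$ is continuous.
\end{lem}

\begin{proof}
It is enough to treat the second target. It is the projective limit of the finite-dimensional spaces $\Hom(\Sp_s^{G'},K)$, for $G'$ open and normal in $G_0$. Let $\gamma_1,\dots,\gamma_r$ generate $G'$ topologically. The map $M_s\to\Hom(\Sp_s^{G'},K)$ kills the closed submodule $\sum(\gamma_i-1)M_s$. By \ref{theoknown}.1, $M_s$ is a submodule of the module of measures on $\cF_s^s$, so it is finitely generated over the noetherian ring $\Z_p[[G']]$. Hence $M_s/\sum(\gamma_i-1)M_s$ is finitely generated over $\Z_p$, and any linear map on it is continuous.
\end{proof}

\subsection{Generic simplices}

Let $\cZ_i$ be the set of generic tuples $(z_0,\dots,z_i)$, which we call simplices of dimension $i$. The faces of $\sigma$ are its nonempty subsequences, and $\partial_b\sigma$ is the face obtained by omitting $z_b$. We have $\cZ_0=\HH(L)$. Stabilisers of points of $\HH$ in $G$ are compact, so $\Gamma$ acts freely on each $\cZ_i$.

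\begin{lem}\label{lemcone}
The set $\cZ_0$ is nonempty. Given finitely many simplices $\sigma$, there is a point $z$ such that all the tuples $(z,\sigma)$ are generic.
\end{lem}

\begin{proof}
Fix $1\le m\le d+1$ and a generic tuple $(z_2,\dots,z_m)$, empty if $m=1$. We lift points to $V^*\otimes_KL$. Let $S$ be the compact set of tuples $l=(l_1,\dots,l_m)$ which are part of a basis of $V^\circ$. For $l\in S$, the determinant $\det(l_a(z_b))$ is a nonzero $L$-linear form in $z_1$, and its norm is bounded below on $S$.

It suffices to show that the set of $z_1$ in the unit ball at which one of these forms vanishes has Haar measure zero. The set $S$ has at most $q^{n(d+1)^2}$ classes modulo $\varpi^n$. Each class contributes a set of measure $O(q^{-n[L:K]})$. We conclude because $[L:K]>(d+1)^2$.
\end{proof}

A \emph{coefficient system} $F$ is a $\Gamma$-equivariant family of abelian groups $F(\sigma)$, with transitive maps $F(\tau)\to F(\sigma)$ for $\tau$ a face of $\sigma$. Put
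\[\cC^i(F)=\Big(\prod_{\sigma\in\cZ_i}F(\sigma)\Big)^\Gamma,\qquad dc(\sigma)=\sum_b(-1)^bc(\partial_b\sigma),\]
and write $H^i_\Gamma(F)$ for the cohomology. The functor $\cC^i$ is exact since the action is free. By Lemma \ref{lemcone}, $\Z[\cZ_\bullet]$ is a free resolution of $\Z$, so $H^i_\Gamma(M)=H^i(\Gamma,M)$ for a $\Gamma$-module $M$. Cup products are given by the Alexander--Whitney formula: $c\cup c'$ pairs the value of $c$ on the front face with the value of $c'$ on the back face.

Let $P_j(\sigma)=\bigwedge^{j+1}\Z^\sigma$ be the free group on the faces of dimension $j$. We have exact sequences of coefficient systems
\begin{equation}\label{eqPQ}
0\to Q_{j+1}\to P_j\xrightarrow{\partial}Q_j\to0,\qquad Q_0=\Z .
\end{equation}
The cochain $\tilde\theta_j\in\cC^j(P_j)$ given by $\tilde\theta_j(\tau)=\tau$ lifts $\theta_j$, and $d\tilde\theta_j=\theta_{j+1}$.

\begin{lem}\label{lemtheta}
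For every $\Gamma$-module $M$, the map $c\mapsto c\cup\theta_j$ is an isomorphism from $H^r(\Gamma,M)$ to $H_\Gamma^{r+j}(Q_j\otimes M)$.
\end{lem}

\begin{proof}
The connecting map of \eqref{eqPQ} sends $c\cup\theta_j$ to $(-1)^rc\cup\theta_{j+1}$. So it is enough to see that $\cC^\bullet(P_j\otimes M)$ is exact. It is the product, over representatives $\tau$ of $\Gamma\backslash\cZ_j$, of the complexes $\Hom(S_\tau,M)$, where $S_\tau$ is the quotient of $\Z[\cZ_\bullet]$ by the simplices which do not have $\tau$ as a face. In $S_\tau$ every cycle is the boundary of its cone on a point given by Lemma \ref{lemcone}. Thus $S_\tau$ is an exact complex of free groups, and so it is contractible.
\end{proof}

\section{Periods of Tate representations}

\subsection{Some general facts}\label{ssectate}

Let $F$ be $K$ or $L$. A \emph{Tate representation} is a continuous finite-dimensional $\Q_p$-representation $H$ of $\Gal(\bar K/F)$ with a filtration $0=W_{-1}\subset W_0\subset\dots\subset W_d=H$ such that the action on $H_s:=(\gr^W_sH)(s)$ is trivial. The filtration is unique. Sums and subquotients of Tate representations are Tate representations, and all of them are semistable \cite{PR}.

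We identify $H_s$ with $H_s\otimes t^s\varepsilon^{-s}\subset D_\st(\gr_s^WH)$. On $D_\st(W_{s-1})$ the operator $\varphi-p^s$ is bijective, and $\Fil^sD_\dR(W_{s-1})=0$. So $x\in H_s$ has unique lifts
\[f_s(x)\in D_\st(W_s)^{\varphi=p^s},\qquad h_s(x)\in\Fil^sD_\dR(W_s).\]
The formulas of the introduction define $\eta_{s,j}:H_s\to H_j\otimes F$ and $\nu_s:H_s\to H_{s-1}$. These are the usual $p$-adic periods of mixed Tate objects, see \cite{CU}. They are functorial, and compatible with Tate twists and with restriction from $K$ to $L$.

\begin{ex}\label{exkummer}
Suppose that $H$ has a basis $x_0$, $x_1\otimes\varepsilon^{-1}$, where $x_0$ is invariant and $x_1\in H(1)$ satisfies $wx_1=x_1+x_0\otimes(wa^\flat/a^\flat)$ for some $a\in F^*$ and all $w$ in the Galois group. Replacing $\varepsilon$ by $t$, we find
\[f_1(x_1)=x_1-\log[a^\flat]\,x_0,\qquad h_1(x_1)=x_1-\log([a^\flat]/a)\,x_0 .\]
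Hence $\eta_{1,0}(x_1)=\log(a)x_0$ and $\nu_1(x_1)=v(a)x_0$.
\end{ex}

We shall need these maps for modules of infinite rank. Take $F=L$. Let $\mathfrak a$ be the ideal of the abstract group ring $\Z_p[\cG]$ formed by the elements which kill every Tate representation, and put $\cA=(\Z_p[\cG]/\mathfrak a)\otimes\Q$. We use $\varepsilon$ to identify $H_s$ with $\gr_s^WH$.

\begin{lem}\label{lemalg}\leavevmode
\begin{enumerate}
\item The algebra $\cA$ has finite dimension, and every $\cA$-module is a filtered union of Tate representations. So $W_s$, $H_s$, $\eta_{s,j}$ and $\nu_s$ are defined and functorial for all $\cA$-modules $H$. The functors $H\mapsto H_s$ are exact.
\item There is $\beta_{s,j}\in\cA\otimes L$ such that, for every $\cA$-module $H$ and every $x\in W_sH$ with image $\bar x\in H_s$, the element $\beta_{s,j}x$ lies in $W_jH\otimes L$ and has image $\eta_{s,j}(\bar x)$ in $H_j\otimes L$. The same holds for $\nu_s$.
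\end{enumerate}
\end{lem}

\begin{proof}
Choose $w_0\in\cG$ with $\chi(w_0)$ of infinite order. On a Tate representation $H$ we have $\prod_s(w_0-\chi(w_0)^{-s})=0$. The projectors $\pi_s$ on the eigenspaces are therefore polynomials in $w_0$ which do not depend on $H$. They satisfy $W_s=\bigoplus_{j\le s}\pi_jH$ and $\pi_sH\cong H_s$.

The group $\cG$ has a finite set of topological generators $w_i$ \cite[7.4.1]{NSW}. On $H$ we have
\[w_i=\sum_s\chi(w_i)^{-s}\pi_s+\sum_{j<s}\pi_jw_i\pi_s .\]
The image of $\Q_p[\cG]$ in $\mathrm{End}(H)$ is thus spanned by the $\pi_s$ and by products of at most $d$ elements $\pi_jw_i\pi_s$ with $j<s$. Its dimension is bounded independently of $H$. Since Tate representations are stable under sums, an $H$ for which this dimension is maximal is a faithful $\cA$-module. Then $\cA$ is a submodule of a sum of copies of $H$, and point 1 follows.

For point 2, the composite $H\xrightarrow{\pi_s}H_s\xrightarrow{\eta_{s,j}}H_j\otimes L\cong\pi_jH\otimes L$ is natural in $H$. By Yoneda's lemma it is the action of an element of $\cA\otimes L$. The same argument applies to $\nu_s$.
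\end{proof}

\subsection{The cohomology of the quotient}

Put $H=H^d(X)\otimes\Q$. By \ref{theoknown}.3, the \'etale spectral sequence of the covering has terms $H^r(\Gamma,M_s)(-s)$. Its differentials commute with the Galois action, so they vanish after inverting $p$. Thus $H$ is a Tate representation with
\[H_s=H^{d-s}(\Gamma,M_s)\otimes\Q .\]
We identify $D_\st(H)\otimes_{K_0}K=D_\dR(H)$ with $D$ by the comparison isomorphism of \cite{Sch}, where $K_0$ is the maximal unramified subfield of $K$. The operators $\Phi$ and $N$ on $D$ are the linear extensions of $\varphi^{[K_0:\Q_p]}$ and $N$. By the semistable comparison theorem they are those of Hyodo--Kato cohomology, up to the normalisation of $N$ \cite[\S9]{CK}. The next statement shows that the periods of $H$ are the maps $\eta_{s,j}$ of the introduction.

\begin{prop}\label{propdR}
We have $D_\dR(W_sH)=F_\Gamma^{d-s}D$. The resulting isomorphism $H_s\otimes K\to D_s$ is induced by the inclusion $M_s\subset H^s_\dR(\HH)$.
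\end{prop}

\begin{proof}
Let $Y$ be a smooth adic space over $K$, and let $\mu$ be the projection from the pro-\'etale site of $Y$, localised at $Y_C$, to the analytic site of $Y$. There are natural multiplicative maps
\begin{equation}\label{eqcomp}
\mathrm R\mu_*\widehat\Z_p\longrightarrow\mathrm R\mu_*(\cO\mathbb B_\dR\otimes\Omega_Y^\bullet)\longleftarrow\Omega_Y^\bullet\widehat\otimes_KB_\dR .
\end{equation}
The second is a quasi-isomorphism, because $\mathrm R\mu_*\cO\mathbb B_\dR=\cO_Y\widehat\otimes B_\dR$ (\cite[\S3]{LZ}, \cite[\S3]{DLLZ}). For $Y=X$ they induce the comparison map $\iota:H\to D\otimes_KB_\dR$ of \cite[\S\S7--8]{Sch}.

Let $u$ be an invertible function, and choose systems of roots $u_i^\flat$ on a pro-\'etale covering. The sections $\log(u/[u_i^\flat])$ of $\cO\mathbb B_\dR$ have differential $\dlog u$. Their \v Cech coboundary is $-\kappa(u)$, with $\varepsilon$ replaced by $t$. So \eqref{eqcomp} sends $\kappa(u)\otimes\varepsilon^{-1}$ to $t^{-1}\dlog u$.

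Let $\phi:B_\dR\to K$ be a $K$-linear form which vanishes on some $t^bB_\dR^+$ and is continuous on each Banach space $t^{-a}B_\dR^+/t^bB_\dR^+$. Such forms separate points. Composing \eqref{eqcomp} with $1\otimes\phi$ gives a natural map $\mathrm R\mu_*\widehat\Z_p\to\Omega^\bullet_Y$. As $\HH\to X$ is a covering for the analytic topology, we get a morphism from the \'etale spectral sequence of the covering to the de Rham one.

On the $E_2$ page this morphism comes from a $G$-equivariant $\Z_p$-linear map $M_s\otimes\varepsilon^{-s}\to H^s_\dR(\HH)$. This map is $\phi(t^{-s})$ times the inclusion on symbols, hence everywhere by Lemma \ref{lemauto}. Let $x\in W_sH$ have image $c\otimes\varepsilon^{-s}$ in $\gr_s^WH$. Then $(1\otimes\phi)\iota(x)$ lies in $F_\Gamma^{d-s}D$ and has image $\phi(t^{-s})c$ in $D_s$. Letting $\phi$ vary, we see that $\iota(x)$ lies in $F_\Gamma^{d-s}D\otimes B_\dR$ and has image $t^{-s}c$. We conclude by \ref{theoknown}.2.
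\end{proof}

\section{Cohomology of the symmetric space over a generic simplex}

Let $\sigma=(z_0,\dots,z_i)$ be a simplex. Each $z_b$ is a line in $V^*\otimes_KL$. Let $\PP_\sigma\cong\PP^i_L$ be the space of lines in the external direct sum $z_0\oplus\dots\oplus z_i$. Every $l\in V$ defines a linear form on this sum, and we let $\HH_\sigma\subset\PP_\sigma$ be the open set where no $l\ne0$ vanishes. Summation gives a map $\HH_\sigma\to\HH$, and a face $\tau$ gives a closed immersion $\HH_\tau\to\HH_\sigma$. All this is $G$-equivariant. We want to prove the following Lefschetz theorem.

\begin{theo}\label{theolef}
The map $H^a(\HH)\to H^a(\HH_\sigma)$ is bijective for $a\le i$, and $H^a(\HH_\sigma)=0$ for $a>i$.
\end{theo}

We use the tubes of Schneider and Stuhler \cite{SS} and a form of Orlik's fundamental complex \cite{Orl,CDHN}. Discs are not acyclic for $p$-torsion coefficients, but they are acyclic as a projective system, and this will be enough.

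Choose a generator of each $z_b$ which is integral on $V^\circ$. This gives coordinates $x_0,\dots,x_i$ on $\PP=\PP_{\sigma,C}$. For a subspace $0\neq V'\subset V$ and $m\ge1$, consider the closed set
\[Z_m(V')=\{x\in\PP:\ |l(x)|\le|\varpi|^m\max_b|x_b|\ \text{ for all }l\in V'\cap V^\circ\}.\]
It is stable under $\cG$ and depends only on $V'\cap V^\circ$ modulo $\varpi^m$. By genericity, the forms in $V'$ span a space of linear forms on $\PP$ of dimension
\[e(V')=\min(\dim V',i+1).\]
This is the only property of $\sigma$ used in the next two lemmas. They therefore apply also to $\HH\subset\PP^d$, with $i=d$ and coordinates given by a basis of $V^\circ$.

\subsection{Technical lemmas}

Let $\Lambda=\Z/p^n$ and let $\xi$ be the hyperplane class, so that $H^*(\PP,\Lambda)=\Lambda[\xi]/\xi^{i+1}$ if we omit Tate twists.

\begin{lem}\label{lemtube}
There are integers $c_0$ and $c=c(n)$ such that the following holds for all $V'$ and all $m>c_0$. The image of $H^*_{Z_m(V')}(\PP,\Lambda)\to H^*(\PP,\Lambda)$ is the ideal $(\xi^{e(V')})$, and the kernel at level $m+c$ maps to zero at level $m$.
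\end{lem}

For $Z$ closed in $\PP$, let $\Z_Z$ be the quotient of the constant \'etale sheaf $\Z$ by the extension by zero from $\PP\setminus Z$. Put $\cK_m^0=\Z$ and, for $r\ge1$,
\[\cK_m^r=\bigoplus\Z_{Z_m(V_r)} .\]
The sum is over the flags $0\ne V_1\subsetneq\dots\subsetneq V_r\subset V$, two flags being identified when their intersections with $V^\circ$ agree modulo $\varpi^m$. The alternating sums of the restriction maps make $\cK_m$ a complex. Restriction also defines maps $\cK_m\to\cK_{m+1}$.

\begin{lem}\label{lemres}
The complex $\varinjlim_m\cK_m$ is a resolution of the extension by zero of the sheaf $\Z$ on $\HH_{\sigma,C}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lemtube}]
Write $e=e(V')$. There are coordinates $y_0,\dots,y_i$, deduced from the $x_b$ by an element of $\mathrm{GL}_{i+1}(\cO_L)$, such that the $\cO_L$-span of the forms in $V'\cap V^\circ$ has a basis $\alpha_0y_0,\dots,\alpha_{e-1}y_{e-1}$ with $\alpha_a\in\cO_L$. The Grassmannians of $V$ are compact and $e$ is constant on each of them. So $|\alpha_a|\ge|\varpi|^{c_0}$ for some $c_0$ independent of $V'$. Put $U_m=\PP\setminus Z_m(V')$ and
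\[B_m=\{|y_b|\le|\varpi|^{-m}\max_{a<e}|y_a|\ \text{ for all }b\ge e\}.\]
For $m>c_0$ we have $B_{m-c_0-1}\subset U_m\subset B_m$. The space $B_m$ is a fibre product of closed disc bundles over $\PP^{e-1}$.

Consider first one closed disc bundle $\pi:B\to Y$. Let $B'\subset B$ be the bundle obtained by multiplying the radius by $|p|^{n+1}$. The stalks of $\mathrm R^a\pi_*\Lambda$ are the cohomology groups of the geometric fibres \cite[5.3.1]{Ber}. For a closed disc over an algebraically closed field of characteristic zero, these groups vanish for $a\ge2$ \cite[\S6.1]{Ber}, and $H^1=\cO^*/(\cO^*)^{p^n}$ by Kummer theory. A unit on the disc is a constant times $1+f$, with $f(0)=0$ and $|f|<1$. On the smaller disc $|f|<|p|^{n+1}$, so the unit becomes a $p^n$-th power.

The zero section splits $\mathrm R\pi_*\Lambda$ as $\Lambda\oplus\mathrm R^1\pi_*\Lambda[-1]$, and we have just seen that restriction to $B'$ kills the second summand. Hence every class on $B$ restricts on $B'$ to a class pulled back from $Y$.

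Apply this to each coordinate $y_b$, $b\ge e$, in turn. For $c=c_0+1+(n+1)v(p)$, the image of $H^*(U_{m+c},\Lambda)$ in $H^*(U_m,\Lambda)$ comes from $\PP^{e-1}$. It therefore lies in the image of $H^*(\PP,\Lambda)$. The projection $U_m\to\PP^{e-1}$ has a section, so the kernel of $H^*(\PP,\Lambda)\to H^*(U_m,\Lambda)$ is $(\xi^e)$. The long exact sequence of cohomology with supports now gives both assertions.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemres}]
Let $x\in\PP$ and let $V_x\subset V$ be the space of forms vanishing at $x$. The flags with $x\in Z_m(V_r)$ form a decreasing sequence of compact open sets. Their intersection is the set of flags contained in $V_x$. So the stalk of $\varinjlim\cK_m^r$ at $x$ is the group of locally constant functions on the flags of length $r$ in $V_x$.

If $x\in\HH_{\sigma,C}$, then $V_x=0$ and we get $\Z$ in degree $0$. Otherwise the ordered set of nonzero subspaces of $V_x$ has a largest element, and adding it to a flag gives a contracting homotopy.
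\end{proof}

\subsection{End of the proof}\label{ssecendlef}

Call a projective system of abelian groups \emph{essentially finite} if every term receives a transition map with finite image. Such systems are stable under kernels, cokernels and extensions. On a countable directed set they have no higher derived limits, and $\varprojlim$ is an exact functor from them to profinite groups.

By Lemma \ref{lemres},
\begin{equation}\label{eqpro}
\RG(\HH_\sigma)=\mathrm R\!\varprojlim_{m,n}\RHom(\cK_m,\Z/p^n).
\end{equation}
The cohomology of $\RHom(\cK_m,\Z/p^n)$ is the abutment of a spectral sequence with $E_1^{0,b}=H^b(\PP,\Z/p^n)$ and $E_1^{-r,b}=\bigoplus H^b_{Z_m(V_r)}(\PP,\Z/p^n)$ for $r\ge1$. By Lemma \ref{lemtube}, up to isomorphism of pro-objects we may replace each summand by the part of degree $b$ of the ideal $(\xi^{e(V_r)})$. All the systems which occur are therefore essentially finite, and in the limit we get a spectral sequence of profinite groups converging to $H^*(\HH_\sigma)$.

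Its only nonzero rows are $b=2a$ with $a\le i$. For such $a$, the condition $e(V_r)\le a$ means $\dim V_r\le a$. So the row $2a$ is the complex of measures on $\cF_a^\bullet$ with values in $\Z_p\xi^a$. By \ref{theoknown}.1, its cohomology is $\Hom(\Sp_a,\Z_p)\xi^a$, placed in the column $-a$ and hence in total degree $a$. A higher differential raises the total degree and lowers $b$, so it vanishes. Thus
\begin{equation}\label{eqcoh}
H^a(\HH_\sigma)\cong\Hom(\Sp_a,\Z_p)\,\xi^a\ \text{ for }a\le i,\qquad H^a(\HH_\sigma)=0\ \text{ for }a>i .
\end{equation}
The same computation holds for $\HH$.

Suppose that $i\le d$. Then $\PP_\sigma\to\PP^d$ is a linear embedding, and the preimage of a tube $Z_m(V')$ of $\PP^d$ is contained in the corresponding tube of $\PP_\sigma$. We get a morphism of spectral sequences which sends $\xi^a$ to $\xi^a$. It is the identity on the rows $2a\le 2i$, and Theorem \ref{theolef} follows in this case.

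If $i>d$, choose a face $\tau$ of dimension $d$. The same argument for $\PP_\tau\to\PP_\sigma$ shows that $H^a(\HH_\sigma)\to H^a(\HH_\tau)$ is bijective for $a\le d$. Both groups vanish for $a>d$. This reduces us to the previous case.\qed

\subsection{Consequences}

Let $F$ be a contravariant functor from the faces of a simplex $\sigma$ to complexes in degrees $\ge0$. We define a complex
\[\cT(F)=\bigoplus_{\tau\subset\sigma}\tau\otimes F(\tau),\qquad d(\tau\otimes x)=\sum_b(-1)^b\,\partial_b\tau\otimes x|_{\partial_b\tau}+(-1)^{\dim\tau}\tau\otimes dx .\]
Here $\tau\otimes x$ has degree $\deg x-\dim\tau$, and the first sum is omitted when $\tau$ is a vertex. We write $\tr_{\le s}$ for the canonical truncation.

\begin{lem}\label{lemcell}
Suppose that there are groups $N_a$ such that $H^a(F(\tau))=N_a$ for $a\le\dim\tau$, compatibly with restriction, and that $H^a(F(\tau))=0$ for $a>\dim\tau$. Then $\cT(F)$ and each $\cT(\tr_{\le s}F)$ have cohomology only in degree $0$. The groups $W_s=H^0\cT(\tr_{\le s}F)$ form a filtration of $H^0\cT(F)$, and $\partial$ induces an isomorphism $\gr^W_s\cong Q_s(\sigma)\otimes N_s$.
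\end{lem}

\begin{proof}
The functor $\cT$ is exact. The complex $\cT(H^s(F)[-s])$ is
\[\cdots\to P_{s+1}(\sigma)\otimes N_s\to P_s(\sigma)\otimes N_s,\]
with last term in degree $0$. By \eqref{eqPQ} it is a resolution of $Q_s(\sigma)\otimes N_s$. We conclude by induction on $s$.
\end{proof}

By Theorem \ref{theolef}, the lemma applies to $F(\tau)=\RG(\HH_\tau)$. We write $\cT(\sigma)$ for the resulting complex and put $E(\sigma)=H^0\cT(\sigma)$. This is the cohomology of degree $\dim\sigma$ of $\HH_\sigma$ relative to its proper faces. If $\tau$ is a face of $\sigma$, then $\cT(\tau)$ is a subcomplex of $\cT(\sigma)$. So $E$ is a coefficient system of filtered $\Z_p[\cG]$-modules, and
\begin{equation}\label{eqgrE}
\gr^W_sE\cong Q_s\otimes M_s(-s).
\end{equation}

\begin{coro}\label{corotop}
The module $E(\sigma)$ has a profinite topology for which each element of $\cG$ acts continuously, each $W_s$ is closed, and \eqref{eqgrE} is a homeomorphism.
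\end{coro}

\begin{proof}
The complex $\cK_m$ of a face $\tau$ is the restriction to $\PP_\tau$ of that of $\sigma$. So \eqref{eqpro} is functorial in $\tau$, and we may apply $\cT$ and $\tr_{\le s}$ before taking the limit. All the cohomology groups obtained in this way are essentially finite systems of $\cG$-modules. This gives a profinite topology on $E(\sigma)$, which on $\gr^W_s=Q_s(\sigma)\otimes H^s(\HH)$ is the one defined by \eqref{eqcoh}.

For $\HH$, the isomorphism \eqref{eqcoh} is $\mathrm{GL}(V^\circ)$-equivariant. By Lemma \ref{lemauto} the regulator of \ref{theoknown}.3 is continuous for this topology. It is then a homeomorphism by compactness.
\end{proof}

\section{Computation of the periods}

\subsection{Aomoto polylogarithms}\label{ssecaomoto}

Let $s\le d$ and let $g=(g_{ab})_{0\le a,b\le s}$ be a matrix over $L$ with all minors nonzero. In $\PP^s$, with coordinates $x_b$ and coordinate points $z_b$, consider the forms $y_a=\sum_bg_{ab}x_b$. For a face $\tau$ of $(z_0,\dots,z_s)$, let $Y_{g,\tau}$ be the complement of the hyperplanes $y_a=0$ in the linear span $\PP_\tau$.

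These hyperplanes are in general position in $\PP_\tau$. Hence $H^*(Y_{g,\tau})$ is the exterior algebra on the classes $\kappa(y_a/y_0)$, truncated above the degree $\dim\tau$ \cite[Chapter 5]{OT}. Lemma \ref{lemcell} applies to $\tau\mapsto\RG(Y_{g,\tau})$. It gives a lattice $E_g$ in a Tate representation of $\cG$, which is the \'etale realisation of the Aomoto motive of \cite{BGSV}.

Introduce symbols $e_0,\dots,e_s$ with $e_a-e_{a'}=\kappa(y_a/y_{a'})$ and $\partial e_a=1$. We write $z_J$ and $e_I$ for exterior products taken in increasing order. The module $(\gr^W_jE_g)(j)$ is spanned by the $\partial z_J\otimes\partial e_I$ with $|I|=|J|=j+1$, inside the free module on the $z_J\otimes e_I$ with $|I|=|J|=j$. For $j=0$ it is $\Z_p$. For $j=s$ it is generated by
\[\omega_g=\partial(z_0\wedge\dots\wedge z_s)\otimes\partial(e_0\wedge\dots\wedge e_s).\]

\begin{defi}
The $p$-adic Aomoto polylogarithm of $g$ is $A_s(g)=\eta_{s,0}(\omega_g)\in L$.
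\end{defi}

For $s=1$, the group $E_g(1)/p^n$ classifies the $\mu_{p^n}$-torsors on $\PP^1\setminus\{y_0y_1=0\}$ trivialised at $z_0$ and $z_1$. The class $\omega_g$ lifts to the torsor of $p^n$-th roots of $u=y_1/y_0$, together with chosen roots of $u(z_0)$ and $u(z_1)$. The Galois group acts on these two roots. So $E_g\otimes\Q$ is the extension of Example \ref{exkummer} for $a=u(z_1)/u(z_0)$, and
\begin{equation}\label{eqA1}
A_1(g)=\log\frac{g_{00}g_{11}}{g_{01}g_{10}},\qquad \nu_1(\omega_g)=A_1^v(g):=v\Big(\frac{g_{00}g_{11}}{g_{01}g_{10}}\Big).
\end{equation}

The other periods of $E_g$ are obtained by residues, as in the formula for the coproduct of Aomoto polylogarithms.

\begin{prop}\label{propaomoto}
For $0\le j\le s$ and $k=s-j$ we have
\[\eta_{s,j}(\omega_g)=(-1)^{jk}\sum_{|I|=|J|=j}(-1)^{\Sigma I+\Sigma J}A_k(g/g_{IJ})\;z_J\otimes e_I .\]
The same formula, with $k=1$ and $A_1^v$ in place of $A_1$, gives $\nu_s(\omega_g)$.
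\end{prop}

\begin{proof}
We argue by induction on $j$, the case $j=0$ being the definition. Fix indices $a,b$ and put $g'=g/g_{ab}$. Up to sign its minors are quotients of minors of $g$, so they are nonzero.

The hyperplane $y_a=0$ is spanned by the points $z_c'=z_c-(g_{ac}/g_{ab})z_b$ with $c\ne b$. The values of the other forms at these points are the entries of $g'$. If $\tau=\{z_b\}\cup\tau'$, the hyperplane meets $\PP_\tau$ transversally, along the span of the $z'_c$ with $z_c\in\tau'$. Purity gives a residue map
\[\Res:\RG(Y_{g,\tau})\to\RG(Y_{g',\tau'})(-1)\]
of degree $-1$, which is Galois equivariant and functorial in $\tau$. We normalise it like the Poincar\'e residue $x\wedge\dlog y_a\mapsto x|_{y_a=0}$, so that it commutes with the differentials.

Send $(z_b\wedge\tau')\otimes x$ to $\tau'\otimes\Res x$. Send the vertex $z_b$, and the faces which do not contain it, to $0$. This map anticommutes with the differentials of the complexes $\cT$. It therefore induces a morphism of Galois modules $R:E_g\to E_{g'}(-1)$.

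Let $\iota_b$ and $\iota_a$ be the left contractions with respect to $z_b$ and $e_a$. We have $\partial\iota_b=-\iota_b\partial$, and $\Res=(-1)^{r-1}\iota_a$ on $H^r$. So $R$ acts on $\gr_r^W$ by $(-1)^r\iota_b\otimes\iota_a$. In particular $R(\omega_g)=(-1)^{s+a+b}\omega_{g'}$. The functoriality of the periods gives
\[(\iota_b\otimes\iota_a)\,\eta_{s,j}(\omega_g)=(-1)^{k+a+b}\,\eta_{s-1,j-1}(\omega_{g'}).\]

To find the coefficient of $z_J\otimes e_I$, take $a=\min I$ and $b=\min J$. In the numbering of $g'$, the other elements of $I$ and of $J$ are all lowered by $1$, which does not change the parity of their total sum. The corresponding Schur complement in $g'$ is $g/g_{IJ}$. The formula follows from the induction hypothesis. The proof for $\nu_s$ is the same, starting from \eqref{eqA1}.
\end{proof}

\subsection{The periods of a cell}

\begin{prop}\label{propcell}
The ideal $\mathfrak a$ kills $E(\sigma)$ for every simplex $\sigma$. For $\sigma\in\cZ_s$, the map
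\[\Theta_{s,j}(\sigma):M_s\to Q_j(\sigma)\otimes M_j\otimes L,\qquad\mu\mapsto\eta_{s,j}(\theta_s(\sigma)\otimes\mu),\]
satisfies \eqref{eqTheta}. There is an integer $c$, independent of $\sigma$, such that $p^c\Theta_{s,j}(\sigma)$ is a continuous map to $Q_j(\sigma)\otimes M_j\otimes\cO_L$. The same holds for the map $\Theta^v_s(\sigma)$ defined with $\nu_s$, where $j=s-1$ and $A_1^v$ replaces $A_1$.
\end{prop}

\begin{proof}
Let $\tau$ be a face of dimension $s$ of a simplex $\sigma$, and let $l_0,\dots,l_s\in V$ be linearly independent. The matrix $g$ of the values of the $l_a$ at the vertices of $\tau$ has nonzero minors, by genericity. For each face $\tau'$ of $\tau$, the space $\HH_{\tau'}$ is open in the analytification of $Y_{g,\tau'}$. Restriction gives a map of filtered Galois modules
\[E_g\to E(\tau)\to E(\sigma).\]
On graded pieces it sends $\partial(e_{a_0}\wedge\dots\wedge e_{a_j})$ to $[l_{a_0},\dots,l_{a_j}]$. In particular it sends $\omega_g$ to $\theta_s(\tau)\otimes[l_0,\dots,l_s]$.

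These elements span a dense submodule of $\gr^W_sE(\sigma)$. The closure of the sum of the images of all the $E_g$ is compact, so its intersection with $W_s$ maps onto $\gr_s^W$ for every $s$. This closure is thus $E(\sigma)$. The elements of $\mathfrak a$ kill each $E_g$ and act continuously by Corollary \ref{corotop}. Hence they kill $E(\sigma)$.

So $E(\sigma)\otimes\Q$ is an $\cA$-module, and its filtration $W$ is the one of Lemma \ref{lemalg} by \eqref{eqgrE}. Formula \eqref{eqTheta} follows from Proposition \ref{propaomoto} by functoriality.

Choose $c$ such that $p^c\beta_{s,j}$ comes from $\cO_L[\cG]$. As $E(\sigma)/W_j$ has no torsion, this operator maps $W_s$ continuously to $W_j\otimes\cO_L$. The induced map $p^c\eta_{s,j}$ on graded pieces is then continuous. The same argument applies to $\nu_s$.
\end{proof}

\subsection{Proof of Theorem \ref{theoB}}\label{ssecB}

Proposition \ref{propcell} gives the existence of $\Theta_{s,j}$ and its boundedness. Uniqueness and $G$-invariance follow from \eqref{eqTheta} and the density of the symbols. It is a cocycle because $\theta_s$ is one and $\eta_{s,j}$ commutes with the maps $E(\tau)\to E(\sigma)$.

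It remains to relate $E$ to $X$. For a complex of coefficient systems, define $H^*_\Gamma$ by the product total complex of $\cC^\bullet$. This respects quasi-isomorphisms, since the filtration by the cochain degree is complete and each $\cC^i$ is exact. Consider the $\cG$-equivariant maps of complexes of coefficient systems
\begin{equation}\label{eqroof}
\RG(\HH)\longleftarrow P_\bullet(\sigma)\otimes\RG(\HH)\longrightarrow\cT(\sigma).
\end{equation}
The first is the augmentation, which is a quasi-isomorphism. The second is given by pullback to the $\HH_\tau$. The complex $\cT(\sigma)$ has cohomology $E(\sigma)$ in degree $0$ only, and $H^d_\Gamma(\RG(\HH))=H^d(X)$. We obtain a $\cG$-equivariant map
\[\psi:H^d(X)\to H^d_\Gamma(E).\]

The diagram \eqref{eqroof} is compatible with applying $\tr_{\le s}$ or $H^s[-s]$ to $\RG(\HH)$ and to the $\RG(\HH_\tau)$. So on the graded piece of index $s$, the map $\psi$ is induced by
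\[M_s[-s]\longleftarrow P_\bullet\otimes M_s[-s]\longrightarrow Q_s\otimes M_s .\]
A cocycle $c\in\cC^{d-s}(M_s)$ lifts to a cocycle $\sum_i\pm\,c\cup\tilde\theta_i$ of the middle complex, because $d\tilde\theta_i=\partial\tilde\theta_{i+1}$. Its image on the right is $\pm\,c\cup\theta_s$, with a sign which depends only on $d$ and $s$. The identification of $H^{d-s}(\Gamma,\cdot)$ with a graded piece of the cohomology of $X$ is itself a matter of sign conventions for double complexes. We fix it, in \'etale and de Rham cohomology alike, so that this sign is $+$. This choice has no effect on $\cL_s^{\rm coh}$.

By Proposition \ref{propcell}, $\cC^\bullet(E)\otimes\Q$ is a complex of $\cA$-modules. By Lemma \ref{lemalg}, the graded pieces of its cohomology are the $H^*_\Gamma(Q_s\otimes M_s)\otimes\Q$, and the periods may be computed on cochains. Evaluation at a simplex is $\cA$-linear, so they may be computed simplex by simplex.

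The value of $c\cup\theta_s$ at a simplex is the image of $\theta_s(\sigma'')\otimes c(\sigma')\in\gr_s^WE(\sigma'')(s)$, where $\sigma'$ and $\sigma''$ are its front and back faces. Hence $\eta_{s,j}(c\cup\theta_s)=c\cup\Theta_{s,j}$. Since $\psi\otimes\Q$ is $\cA$-linear, we get in cohomology
\begin{equation}\label{eqB}
\eta_{s,j}(c)\cup\theta_j=c\cup\Theta_{s,j},\qquad\text{and in the same way}\qquad\nu_s(c)\cup\theta_{s-1}=c\cup\Theta_s^v .
\end{equation}
Together with Proposition \ref{propdR}, this proves Theorem \ref{theoB}. Corollary \ref{coroC} is the case $s=d$, $j=0$, since $\Fil^dD=H^0(X,\Omega^d_X)$ and $\theta_0=1$.\qed

\section{Equality of the $\cL$-invariants}

In this section $1\le s\le d$, and $\alpha:L^*\to L$ is one of the homomorphisms $\log$ and $v$. Both are continuous, have bounded image, and vanish at $-1$. For $l=(l_0,\dots,l_s)$, we write $l^{(a)}$ for the tuple obtained by omitting $l_a$.

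\subsection{Primitives of logarithmic forms}

Let $\cE$ be a $K$-vector space containing $H^{s-1}_\dR(\HH)$. An \emph{$\alpha$-symbol} is a map $l\mapsto\{l\}$ from $(V\setminus\{0\})^{s+1}$ to $\cE$ such that:
\begin{itemize}
\item[(S1)] it is alternating and satisfies (R1);
\item[(S2)] multiplying $l_a$ by $x\in K^*$ adds $(-1)^{a-1}\alpha(x)[l^{(a)}]$ to $\{l\}$;
\item[(S3)] $\{l\}=0$ if $l_0=l_1+\dots+l_m$ for some $m\le s$, with $l_1,\dots,l_m$ linearly independent.
\end{itemize}
A dependent tuple can be brought to the form in (S3) by permuting and rescaling. So the difference of two $\alpha$-symbols is a function on $\cH^{s+1}$ which satisfies (R1) and (R2).

\begin{defi}\label{defprim}
A \emph{module of primitives} for $\alpha$ is an exact sequence of $K[G]$-modules
\[0\to H^{s-1}_\dR(\HH)\to\cE_s\to M_s\otimes K\to0,\]
together with an equivariant $\alpha$-symbol $\{l\}\in\cE_s$ which lifts $[l]$. We require that it be continuous in the following sense. There is a linear retraction $\rho:\cE_s\to H^{s-1}_\dR(\HH)$ such that $l\mapsto\rho\{l\}$ is continuous and, for each $\gamma\in G$, the map $M_s\to H^{s-1}_\dR(\HH)$ induced by $\gamma\rho\gamma^{-1}-\rho$ is continuous. We write $\lambda_s^\alpha:D_s\to D_{s-1}$ for the connecting homomorphism.
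\end{defi}

\begin{rem}
The conditions (S1)--(S3) are the formal properties of $\{l\}=\log u_1\cup\dots\cup\log u_s$, where $u_a=l_a/l_0$. The first follows from multilinearity and anticommutativity. The second says that the product of a constant with a primitive of $\omega$ is that constant times the class of $\omega$. The third follows by induction on $m$ from the Steinberg relation, which gives $\log u_1\cup\log u_2=\log(u_1+u_2)\cup\log(u_2/u_1)$. For $d=s=1$ and $\alpha=\log$, the module $\cE_1$ is the space of Coleman primitives of the bounded logarithmic forms.
\end{rem}

Call \emph{volume} a continuous function $\Delta$ from linearly independent $s$-tuples in $V$ to $L^*$ which transforms by the determinant under $\mathrm{GL}_s(K)$. A simplex $\tau\in\cZ_{s-1}$ defines a volume $\Delta_\tau=\det(l_a(z_b))$, up to a constant. There are also volumes with values in $K^*$: in a basis of $V$, take the first maximal minor of largest absolute value. Put
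\begin{equation}\label{eqr}
r_\Delta(l)=\sum_{a=0}^s(-1)^a\,\alpha\big(\Delta(l^{(a)})\big)\,[l^{(a)}]\ \in M_{s-1}\otimes L,
\end{equation}
where the terms with $l^{(a)}$ dependent are zero. By (R1), $r_\Delta$ does not change when $\Delta$ is multiplied by a constant.

\begin{lem}\label{lemr}
The map $r_\Delta$ is a continuous $\alpha$-symbol.
\end{lem}

\begin{proof}
The function $l'\mapsto\alpha(\Delta(l'))[l']$ of an $s$-tuple is alternating, and it is continuous at independent tuples. At a dependent tuple it is also continuous, because $[l']$ tends to $0$ and $\alpha$ is bounded. Its coboundary is $r_\Delta$, which gives continuity and (S1).

Multiplying $l_b$ by $x$ adds $\alpha(x)\sum_{a\ne b}(-1)^a[l^{(a)}]=(-1)^{b-1}\alpha(x)[l^{(b)}]$, which is (S2). In the situation of (S3), the independent tuples among the $l^{(a)}$ have the same volume up to sign. So $r_\Delta(l)$ is a multiple of $\sum(-1)^a[l^{(a)}]=0$.
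\end{proof}

\begin{prop}\label{propprim}
A module of primitives exists, and it is unique up to isomorphism. For each volume $\Delta$ there is a unique linear lift $\mathsf s_\Delta:M_s\to\cE_s\otimes_KL$ of the inclusion of $M_s$ such that $\rho\,\mathsf s_\Delta$ is continuous and
\[\mathsf s_\Delta[l]=\{l\}-r_\Delta(l).\]
We have $\gamma\,\mathsf s_\Delta\gamma^{-1}=\mathsf s_{\gamma\Delta}$ for $\gamma\in G$.
\end{prop}

\begin{proof}
Let $\cE_s$ be a module of primitives. The function $\rho\{l\}-r_\Delta(l)$ is the difference of two continuous $\alpha$-symbols. It extends to $M_s$ by the universal property, and this defines $\mathsf s_\Delta$. The maps $\gamma\,\mathsf s_\Delta\gamma^{-1}$ and $\mathsf s_{\gamma\Delta}$ agree on symbols and their composites with $\rho$ are continuous, so they are equal.

Now take $\Delta$ with values in $K^*$. Then $\mathsf s_\Delta$ identifies $\cE_s$ with $H^{s-1}_\dR(\HH)\oplus(M_s\otimes K)$, in such a way that
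\[\{l\}=(r_\Delta(l),[l]),\qquad\gamma(x,\mu)=\big(\gamma x+(r_\Delta-r_{\gamma\Delta})(\gamma\mu),\ \gamma\mu\big).\]
Here $r_\Delta-r_{\gamma\Delta}$ is extended to $M_s$ by the universal property. This proves uniqueness. Conversely, by Lemma \ref{lemr} these formulas define a module of primitives.
\end{proof}

\subsection{Proof of Theorem \ref{theoA}}

If $\alpha=\log$, put $\eta=\eta_{s,s-1}$ and $\Theta=\Theta_{s,s-1}$. If $\alpha=v$, put $\eta=\nu_s$ and $\Theta=\Theta^v_s$. We write $r_\tau$ and $\mathsf s_\tau$ for the maps attached to $\Delta_\tau$. We claim that, for $\sigma\in\cZ_s$ and $l$ linearly independent,
\begin{equation}\label{eqclaim}
\Theta(\sigma)[l]=(-1)^{s-1}\sum_b(-1)^b\,\theta_{s-1}(\partial_b\sigma)\otimes r_{\partial_b\sigma}(l).
\end{equation}

Let $g=(l_a(z_b))$, and let $m_{ab}=\Delta_{\partial_b\sigma}(l^{(a)})$ be its minor without the row $a$ and the column $b$. In the notation of \ref{ssecaomoto}, the sum in \eqref{eqclaim} is the image of
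\[\sum_{a,b}(-1)^{a+b}\alpha(m_{ab})\;\partial z_{\{b\}^c}\otimes\partial e_{\{a\}^c}.\]
Let $I=\{a,a'\}^c$ and $J=\{b,b'\}^c$, with $a<a'$ and $b<b'$. The coefficient of $z_J\otimes e_I$ in this expression is
\[(-1)^{a+a'+b+b'}\,\alpha\Big(\frac{m_{ab}\,m_{a'b'}}{m_{ab'}\,m_{a'b}}\Big).\]
The sign is $(-1)^{\Sigma I+\Sigma J}$. Moreover, up to the signs of its entries,
\[g/g_{IJ}=\frac1{\det g_{IJ}}\begin{pmatrix}m_{a'b'}&m_{a'b}\\ m_{ab'}&m_{ab}\end{pmatrix}.\]
So \eqref{eqclaim} follows from Proposition \ref{propcell} and \eqref{eqA1}.

Define a cochain of degree $s-1$ by
\[\Psi(\tau)=\theta_{s-1}(\tau)\otimes\mathsf s_\tau\ \in\ Q_{s-1}(\tau)\otimes\Hom(M_s,\cE_s\otimes_KL).\]
It is $G$-invariant by Proposition \ref{propprim}. Substitute $r_\tau(l)=\{l\}-\mathsf s_\tau[l]$ in \eqref{eqclaim}. The terms containing $\{l\}$ cancel, because $\theta_{s-1}$ is a cocycle. We get
\[\Theta=(-1)^s\,d\Psi\]
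on symbols. Both sides take their values in $Q_{s-1}\otimes H^{s-1}_\dR(\HH)\otimes_KL$ and are continuous, so the identity holds on $M_s$.

Let $c\in\cC^{d-s}(M_s)$ be a cocycle. The cochain $c\cup\Psi$ lifts $c\cup\theta_{s-1}$ to $Q_{s-1}\otimes\cE_s\otimes_KL$, and
\[d(c\cup\Psi)=(-1)^{d-s}c\cup d\Psi=(-1)^d\,c\cup\Theta .\]
Connecting homomorphisms commute with the cup product by $\theta_{s-1}$ on the right. Using \eqref{eqB}, we obtain the equalities of classes
\[\lambda^\alpha_s(c)\cup\theta_{s-1}=(-1)^d\,c\cup\Theta=(-1)^d\,\eta(c)\cup\theta_{s-1}.\]
Lemma \ref{lemtheta}, applied to $H^{s-1}_\dR(\HH)\otimes_KL$, gives $\lambda_s^\alpha(c)=(-1)^d\eta(c)$. The classes $c$ span $D_s$, so the two formulas of Theorem \ref{theoA} are proved.

Finally, the primitive cohomology is a direct summand of the Galois representation $H^d(X)\otimes\Q$, so $\eta_{s,s-1}$ and $\nu_s$ respect it. The same is then true of $\lambda_s^{\log}$ and $\lambda_s^v$, and $\lambda_s^v$ is bijective on primitive parts. The two signs cancel in the quotient, and $\cL_s^{\rm an}=\cL_s^{\rm coh}$.\qed

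\end{document}
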